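\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\D{{\mathbb D}}
\def\T{{\mathbb T}}
\def\H{{\mathbb H}}
\def\P{{\mathbb P}}
\def\EE{{\mathbb E}}
\def\cH{{\mathcal H}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cV{{\mathcal V}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\bf Random conformal weldings as averages of SLE:\\ exact exponents and dimension bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the random Jordan curves of Astala, Jones, Kupiainen and Saksman, obtained by welding the exponentiated Gaussian Free Field with parameter $\gamma\in(0,2)$ to arc length. We show that the Riemann map of such a curve is an explicit average of maps onto complements of spiralling $SLE_{\gamma^2}$ curves. From this we compute its exact scaling exponent at typical thick points of every order. We also prove that the curve has Hausdorff dimension $1+\gamma^2/16+O(\gamma^4)$, with explicit bounds for all $\gamma$. These bounds tend to $9/8$ and $11/8$ at criticality.
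\end{abstract}

\section{Introduction}

We describe the fine geometry of the random curves constructed by Astala, Jones, Kupiainen and Saksman (\cite{AJKS}). Such a curve is the seam between two disks. The boundary of one disk, the \emph{random side}, is measured by the exponential of a Gaussian Free Field. The boundary of the other, the \emph{flat side}, is measured by arc length. The construction works for every subcritical parameter $\gamma$. Tecu (\cite{T}) extended it to variances which increase to the critical value. Both papers raise the question of how the curves are related to Schramm--Loewner Evolution.

Much is known when \emph{both} sides are random with the same parameter. Sheffield (\cite{S}) proved that the seam is then $SLE_{\gamma^2}$, which has dimension $1+\gamma^2/8$ (\cite{B}). Duplantier, Miller and Sheffield (\cite{DMS}) showed that the weights of quantum wedges add under welding, which determines the local exponents. Holden and Powell (\cite{HP}) treated the critical parameter. Analytic constructions with two random sides were given by Kupiainen, McAuley and Saksman (\cite{KMS}) and by Binder and Kojar (\cite{BK}).

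The original curves, which have a flat side, have stayed outside this exact theory. Binder and Smirnov announced that they are not SLE curves (see \cite{S}, \cite{T}). Their dimension is less than $2$, because they bound H\"older domains (\cite{JM}). We know of no other result on their dimension.

We show that the exact theory does reach these curves. Fix a point of the seam, and deform the conformal structure of the flat side by a spiral stretching about that point. The deformations are indexed by a half-plane, and the Riemann map of the random side depends holomorphically on the index. On the boundary of the half-plane the flat side collapses. The random side is then glued to \emph{itself}, and the seam is an SLE. So the Poisson formula expresses the Riemann map as an average of SLE maps. A change of variable makes the large deviation rates of all these SLE maps equal to one convex function, and convexity carries the rate back to the original curve.

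The deformation is a complex earthquake in the sense of McMullen (\cite{M}). The use of holomorphic families to estimate dimension goes back to Astala (\cite{A}). The coupling of section \ref{SecZipper} is that of \cite{S} with a force point, as in \cite[Theorem 5.1]{DMS}, except that the weight is complex. This produces spirals like those of \cite{MS}. Exponential martingales of the reverse Loewner flow are a standard tool (\cite{RS}, \cite{GMS}).

Section \ref{SecResults} states the results. Section \ref{SecWelding} defines the deformation, states the main probabilistic estimate and deduces the exponents and the dimension bounds from it. Section \ref{SecZipper} constructs the SLE curves, and section \ref{SecCollapse} identifies them with the collapsed weldings. Section \ref{SecModulus} contains a modulus estimate, and section \ref{SecTogether} proves the main estimate.

\section{Results}\label{SecResults}

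Let $h$ be the Gaussian Free Field on the unit circle $\T$, with covariance $-2\log|\zeta-\zeta'|$. Fix $\gamma\in(0,2)$ and put
$$a=\gamma^2/4\in(0,1).$$
(The variance $t$ of \cite{T} equals $2a$.) For real $\theta$ with $a\theta^2<1$, let $\nu_\theta$ be the multiplicative chaos $e^{\theta\gamma h/2}|d\zeta|$. Let $\nu$ be $\nu_1$ normalized to have mass $2\pi$, and set $\phi(e^{ix})=\exp(i\nu\{e^{iy}:0\le y\le x\})$.

Write $\Delta=\{|z|>1\}\cup\{\infty\}$. By \cite{AJKS}, almost surely $\phi$ and $\phi^{-1}$ are H\"older continuous, and there are conformal maps $f_+$ of $\D$ and $g$ of $\Delta$ onto the two sides of a Jordan curve $\Gamma$ with $g=f_+\circ\phi$ on $\T$. The map $f_+$ is H\"older continuous. The pair is unique once we require $g(z)=z+O(1/z)$ at infinity.

\begin{theorem}\label{ThExponent}
Let $a\theta^2<1$ and
$$E_\theta=\frac{1+a-2a\theta}{1+a-a\theta}.$$
Almost surely, for $\nu_\theta$-almost every $\zeta$,
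$$\lim_{r\downarrow1}\frac{\log|g(r\zeta)-g(\zeta)|}{\log(r-1)}=E_\theta,\qquad
\lim_{r\downarrow1}\frac{\log g'(r\zeta)}{\log(r-1)}=E_\theta-1 .$$
The measure $g_*\nu_\theta$ on $\Gamma$ has Hausdorff dimension $(1-a\theta^2)/E_\theta$.
\end{theorem}

For $\theta=0$ and $\theta=1$ the measure $g_*\nu_\theta$ is a multiple of harmonic measure on one of the two sides. The formula then gives dimension $1$, in agreement with Makarov's theorem. In the language of \cite{DMS}, the random side near a $\nu_\theta$-typical point is a wedge of weight $W=2(1+2a-2a\theta)$. The theorem says that an arc of $\nu$-length $\ell$ has Euclidean scale $\ell^{4/(W+2)}$. Thus weights still add, with the flat side counting for $2$, although the two sides have different parameters.

\begin{theorem}\label{ThDimension}
Almost surely
$$1+\frac{\gamma^2}{16}-\frac{\gamma^4}{128}\ \le\ \dim_H\Gamma\ \le\ 1+\frac{\gamma^2}{16}+\frac{\gamma^4}{16(4+\gamma^2)} .$$
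\end{theorem}

The upper bound is less than $1+\gamma^2/8$ for every $\gamma$. As $\gamma\uparrow2$ the two bounds tend to $9/8$ and $11/8$, while $SLE_4$ has dimension $3/2$.

Both theorems rest on the following relation with SLE. The curves which appear in it are defined in section \ref{SecZipper}.

\begin{theorem}\label{ThAverage}
Fix $\zeta\in\T$. Almost surely there are conformal maps $g_\sigma$ of $\Delta$, defined for almost every $\sigma\in\R$, such that
$$g(z)=\int_\R \frac{g_\sigma(z)\,d\sigma}{\pi^2+\sigma^2},\qquad 
\log g'(z)=\int_\R \frac{\log g_\sigma'(z)\,d\sigma}{\pi^2+\sigma^2}.$$
For almost every $\sigma$, the map $g_\sigma$ almost surely glues together two arcs of $\T$ issuing from $\zeta$, multiplying $\nu$-length by $e^\sigma$. After an equivalent change of probability, the seam near $g_\sigma(\zeta)$ is a conformal image of the curve generated by reverse $SLE_{\gamma^2}(\rho)$, with $\rho=2+2i\sigma/\pi$ and with the force point at the tip.
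\end{theorem}

We do not determine $\dim_H\Gamma$ exactly. The proofs use H\"older continuity and do not cover $\gamma=2$ itself or the varying variances of \cite{T}. They also need one side to be flat.

\section{The welding problem}\label{SecWelding}

Let $\Sigma$ be the compact class of univalent functions $F(z)=z+O(1/z)$ on $\Delta$. Each of them omits only points of $\{|w|\le2\}$. For $z\in\Delta$ put
$$n=n(z)=-\log(1-|z|^{-2}),$$
so that $|z|-1\asymp e^{-n}$ near $\T$. For a univalent function $F$ let
$$\Lambda_F(z,z')=\log\frac{F(z)-F(z')}{(z-z')F'(z)},$$
with the branch which vanishes on the diagonal. For $F\in\Sigma$, the Grunsky inequalities (\cite[Chapter 3]{P}) give
\begin{equation}\label{Grunsky}
|\log F'(z)|\le n(z).
\end{equation}
They also show that $\Lambda_F(z,\cdot)$ has Dirichlet integral at most $\pi n(z)$. This function vanishes at $z$, so its mean square with respect to harmonic measure from $z$ is at most $n(z)$. Let $I(z)\subset\T$ be the arc of length $e^{-n}$ centered at $z/|z|$. It follows that for large $n$
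\begin{equation}\label{HalfRoots}
|\Lambda_g(z,\zeta)|\le n^{2/3}\quad\text{for at least half of the points }\zeta\in I(z).
\end{equation}

We work on the events
$$\cH_R=\{R^{-1}|I|^R\le\nu(I)\le R|I|^{1/R}\text{ for all arcs $I$ with }|I|\le 1\}.$$
Their probabilities tend to $1$ as $R\to\infty$.

\subsection{The welding problem in our setting}\label{SecDeform}

Fix a \emph{root} $\zeta\in\T$. The M\"obius map $\tau(w)=\zeta(i+w)/(i-w)$ sends the upper half-plane $\H$ onto $\Delta$, with $\tau(0)=\zeta$ and $\tau(i)=\infty$. For real $x$ let $s(x)$ be the $\nu$-length of $\tau([0,x])$, taken with the sign of $x$.

On $S=\{|s|<\pi,\ \Im s<0\}$ the map $\chi(s)=f_+(\phi(\zeta)e^{-is})$ is a conformal chart for the flat side. It satisfies $\chi(s(x))=g(\tau(x))$. For $\sigma\in\overline\H$ define
$$A_\sigma(s)=\log|s|+\frac\sigma\pi\arg s,\qquad -\pi<\arg s<0 .$$
If $\Im\sigma>0$, this is a quasiconformal map of $S$ into a horizontal strip of width $\Im\sigma$. Its Beltrami coefficient is $\frac{i\pi-\sigma}{i\pi+\sigma}\cdot\frac{s}{\bar s}$.

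Let $F_\sigma(w)=w+O(1/w)$ be the quasiconformal map of the plane whose Beltrami coefficient is that of $A_\sigma\circ\chi^{-1}$ on $\chi(S)$ and zero elsewhere. Put
$$g_\sigma=F_\sigma\circ g\in\Sigma .$$
Then $g_{i\pi}=g$, and $g_\sigma(z)$ is holomorphic in $\sigma$ by the Ahlfors--Bers theorem. The family depends on the root, although $g$ does not.

For real $\sigma$ we set $g_\sigma=\lim_{\varepsilon\downarrow0}g_{\sigma+i\varepsilon}$ whenever this limit exists in $\Sigma$. By Fatou's theorem and compactness, it exists for almost every $\sigma$. Since $g_\sigma(z)$ and $\log g_\sigma'(z)$ are bounded in $\sigma$, the Poisson formula at $i\pi$ gives the two identities of Theorem \ref{ThAverage}. The rest of that theorem is proved in section \ref{SecCollapse}.

\subsection{Main probabilistic estimate}

Extend $h$ harmonically to $\Delta$. Then $h(z)$ is a centered Gaussian variable of variance $2n(z)$. Define
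$$\delta(z)=1+a-\frac{\gamma h(z)}{2n},\qquad E(z)=1-\frac{\log g'(z)}{n}.$$
By (\ref{Grunsky}), $E(z)$ lies in the closed disk $\mathcal B=\{|E-1|\le1\}$. For $\delta>0$ and $G\in\C$ with $\xi=\Re G>\delta$ put
\begin{equation}\label{Rate}
\mathcal J(\delta,G)=\frac1{4a}\left[(\delta-1-a)^2+\delta\,\frac{(\xi-\delta-a)^2}{\xi-\delta}+\delta\,\frac{(\Im G)^2}{\xi}\right].
\end{equation}
Put $\mathcal J=\infty$ for all other $G$, including $G=\infty$. This function is lower semicontinuous. As a function of $G$ it is convex, with compact sublevel sets. Finally let
$$J(\delta,E)=\mathcal J\Big(\delta,\frac{2\delta}E-1\Big).$$

\begin{theorem}\label{ThMain}
Let $F\subset(0,\infty)\times\mathcal B$ be compact, let $I<\min_FJ$, and fix $R$. There is a constant $C$ such that for all $z\in\Delta\setminus\{\infty\}$
$$\P\big(\cH_R\cap\{(\delta(z),E(z))\in F\}\big)\le Ce^{-In(z)} .$$
\end{theorem}

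\subsection{Exponents and dimension}

For $\zeta\in\T$ let $z_n(\zeta)$ be the point of the ray through $\zeta$ with $n(z)=n$. For each integer $n$, divide $\T$ into $\lceil e^n\rceil$ equal arcs. The points $z_n$ above their centers are the \emph{grid points} of level $n$.

Replacing $z_n(\zeta)$ by the nearest grid point changes $E$ by $O(1/n)$, by Koebe's theorem. Almost surely it changes $\delta$ by $o(1)$, uniformly in $\zeta$. Indeed, the oscillation of $h$ on a hyperbolic disk of fixed radius has uniformly Gaussian tails.

\begin{proof}[Proof of Theorem \ref{ThExponent}]
Put $b=1-a\theta^2$ and $\delta_\theta=1+a-2a\theta>0$. We use two standard facts about multiplicative chaos (see \cite{RV}). Almost surely, for $\nu_\theta$-almost every $\zeta$,
\begin{equation}\label{Thick}
\frac{h(z_n(\zeta))}{n}\to\theta\gamma,\qquad \nu_\theta(B(\zeta,e^{-n}))=e^{-bn+o(n)} .
\end{equation}
The first says that $\delta(z_n(\zeta))\to\delta_\theta$.

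By (\ref{Rate}), $J(\delta_\theta,E)\ge a\theta^2$. Equality holds only if $G=\delta_\theta+a$, that is, only if $E=E_\theta$. Fix $\varepsilon>0$. By semicontinuity there is $c>0$ such that $J>a\theta^2+3c$ on
$$F=\{(\delta,E):|\delta-\delta_\theta|\le c,\ E\in\mathcal B,\ |E-E_\theta|\ge\varepsilon\}.$$
Apply Theorem \ref{ThMain}, Markov's inequality and the Borel--Cantelli lemma on each $\cH_R$. Almost surely, for large $n$, at most $e^{(b-2c)n}$ grid points of level $n$ have $(\delta,E)\in F$.

Among the corresponding arcs, those of $\nu_\theta$-mass at most $e^{-(b-c)n}$ have total mass at most $e^{-cn}$. So $\nu_\theta$-almost every $\zeta$ lies in only finitely many of them. Together with (\ref{Thick}) this gives $E(z_n(\zeta))\to E_\theta$, which is the second limit in the theorem. Since $E_\theta>0$, integration along the ray bounds $|g(z_n(\zeta))-g(\zeta)|$ by $e^{-E_\theta n+o(n)}$. Koebe's theorem gives the matching lower bound.

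Now let $A\subset\T$ be a set on which all these limits are uniform. By Egorov's theorem such sets exhaust $\nu_\theta$. The set $A$ meets at most $e^{bn+o(n)}$ arcs of level $n$, and $g$ maps each intersection into a disk of radius $e^{-E_\theta n+o(n)}$. Hence $\dim_Hg(A)\le b/E_\theta$.

Conversely, let $B$ be a disk of radius $e^{-E_\theta n}$. Each arc of level $n$ which meets $A\cap g^{-1}(B)$ yields a Koebe disk of radius $e^{-E_\theta n+o(n)}$ around the image of its grid point. These disks have bounded overlap and lie within distance $e^{-E_\theta n+o(n)}$ of $B$. Comparing areas shows that there are $e^{o(n)}$ such arcs. Thus $\nu_\theta(A\cap g^{-1}(B))\le e^{-bn+o(n)}$. By the mass distribution principle, every set of positive $g_*\nu_\theta$-measure has dimension at least $b/E_\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThDimension}]
Theorem \ref{ThExponent} with $\theta=1/2$ gives $\dim_H\Gamma\ge(1-a/4)(1+a/2)$. This is the lower bound.

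For the upper bound put $U=1+\frac a4+\frac{a^2}{4(1+a)}$. We claim that
\begin{equation}\label{UBound}
1-J(\delta,E)\le U\Re E .
\end{equation}
We may assume that $J$ is finite. Let $G=2\delta/E-1$ and $\xi=\Re G$. Expanding (\ref{Rate}) and using the Cauchy--Schwarz inequality,
$$\frac{4a(1-J)}\delta=2+4a-\xi-\frac{(1-a)^2}\delta-\frac{a^2}{\xi-\delta}-\frac{(\Im G)^2}\xi\le4a-\frac{|G-1|^2}{\xi}.$$
Let $\omega=(1-G)/(1+G)\in\D$, and define $u>-1/2$ by $1+\Re\omega=1/(1+u)$. Then $\delta=(1+u)\Re E$, and
$$\frac{|G-1|^2}\xi=\frac{4|\omega|^2}{1-|\omega|^2}\ge\frac{4(\Re\omega)^2}{1-(\Re\omega)^2}=\frac{4u^2}{1+2u}.$$
Therefore
$$1-J\le\Big(1+u-\frac{\psi(u)}a\Big)\Re E,\qquad \psi(u)=\frac{u^2(1+u)}{1+2u}.$$
The bracket is at most $1$ for $u\le0$. For $u>0$ we have $\psi'(u)=u(2+5u+4u^2)/(1+2u)^2\ge u$, so the bracket decreases on $[a,\infty)$. On $[0,a]$ we have $\psi(u)\ge u^2(1+a)/(1+2a)$, so there the bracket is at most $1+\frac{a(1+2a)}{4(1+a)}=U$. This proves (\ref{UBound}).

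Fix $q>U$. Choose $\varepsilon>0$ so small that $1+a-2\sqrt a-\varepsilon>0$. By the Gaussian tail bound, almost surely every grid point of large level has $(\delta,E)$ in the compact set
$$\{|\delta-1-a|\le2\sqrt a+\varepsilon\}\times\mathcal B .$$
On this set $1-J-q\Re E<0$, by (\ref{UBound}) and because $J=\infty$ when $\Re E=0$. So we can cover it by finitely many compact subsets $F$, each satisfying $1-\min_FJ-q\min_F\Re E<-3c$ for some $c>0$.

Write $l(z)=e^{-n}|g'(z)|=e^{-n\Re E(z)}$. Theorem \ref{ThMain} and the Borel--Cantelli lemma show that almost surely, for large $n$,
$$\sum_{z\text{ of level }n}l(z)^q\le e^{-2cn}.$$
Let $I$ be an arc of level $n$. Integrating along rays and applying H\"older's inequality gives
$$(\operatorname{diam}g(I))^q\le C\sum_{k\ge n}e^{c(k-n)}\sum_z l(z)^q .$$
The inner sum runs over the grid points of level $k$ whose arcs meet $I$. Summing over $I$ gives $O(e^{-2cn})$. Hence $\dim_H\Gamma\le q$.
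\end{proof}

\section{The Gaussian Free Field and the zipper}\label{SecZipper}

In this section $\sigma$ is real, and
$$\rho=2+2i\sigma/\pi,\qquad Q=2/\gamma+\gamma/2 .$$
A \emph{free field} is the free boundary Gaussian Free Field on $\H$, taken modulo constants. Its covariance is $\cG(w,w')=-\log|w-w'|-\log|w-\overline{w'}|$. We write $\nu_{\mathbf h}$ for the boundary measure $e^{\gamma\mathbf h/2}dx$ of a field $\mathbf h$. It is defined up to a constant factor, and it is covariant under the coordinate changes $\mathbf h\mapsto\mathbf h\circ f+Q\log|f'|$ (\cite{DS}).

For a continuous function $W$ with $W_0=0$, the reverse Loewner flow is
$$df_t(w)=-\frac{2\,dt}{f_t(w)}-dW_t,\qquad f_0(w)=w .$$
We write $f_{t_0,t}$ for the flow started at time $t_0$. If $W/\gamma$ is a Brownian motion and $t$ is fixed, the following facts are known.
\begin{itemize}
\item[(Z1)] The map $f_t$ sends $\H$ onto the complement of a simple arc, and it is locally H\"older continuous on $\overline\H$ (\cite{RS}). Hence the arc is removable for continuous $W^{1,2}$ functions (\cite{JS}). The arc has finite $p$-variation for some $p<2$ (\cite{W}).
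\item[(Z2)] Let $\tilde h$ be an independent free field, and let $\mathbf k=(\tilde h+\frac2\gamma\log|\cdot|)\circ f_t+Q\log|f_t'|$. Almost surely $\nu_{\mathbf k}[x',0]=\nu_{\mathbf k}[0,x]$ whenever $x'<0<x$ and $f_t(x')=f_t(x)$ (\cite[Theorem 1.3]{S}).
\end{itemize}

\subsection{Construction}

We need a flow whose force point $Z_t\in\H$ starts at the origin:
\begin{equation}\label{SDE}
dZ_t=-\frac{2\,dt}{Z_t}-dW_t,\qquad dW_t=\gamma\,dB_t-\Re\frac\rho{Z_t}\,dt,\qquad Z_{0+}=0 .
\end{equation}
Let $(V_u)_{u\in\R}$ be the stationary solution of
$$dV=(\sigma/\pi-V)\,du+\gamma\sqrt{(1+V^2)/2}\;d\tilde B_u .$$
This diffusion is ergodic. Its invariant density is of order $|V|^{-2-4/\gamma^2}$ at infinity, so $\EE V^2<\infty$. Put
$$t(u)=\frac12\int_{-\infty}^ue^{2v}(1+V_v^2)\,dv,\qquad Z_{t(u)}=e^u(V_u+i).$$
By stationarity, $Z_{0+}=0$ and $\int_0^t|Z_{t'}|^{-1}dt'<\infty$. By It\^o's formula and L\'evy's theorem, $B=(\frac\sigma\pi\Im Z-\Re Z)/\gamma$ is a Brownian motion in the natural filtration $(\cF_t)$. The function
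$$W_t=-\Re Z_t-\int_0^t2\Re(1/Z_{t'})\,dt'$$
then satisfies (\ref{SDE}). We call its flow reverse $SLE_{\gamma^2}(\rho)$.

Since $\Im Z$ increases, the drift of $W$ is bounded after any time $t_0>0$. Given $\cF_{t_0}$, Girsanov's theorem shows that on bounded time intervals $f_{t_0,\cdot}$ is equivalent in law to the flow without drift.

\subsection{Properties}

\begin{lemma}\label{LemArc}
Almost surely the following hold for all $t\in(0,1]$. The map $f_t$ sends $\H$ onto the complement of a simple arc $K_t$ from $0$ to $Z_t$. It is continuous on $\overline\H$, and $f_t(0)=Z_t$. Let $[x_t^-,x_t^+]=f_t^{-1}(K_t)$. On compact subintervals of $(x_t^-,x_t^+)\setminus\{0\}$, the map $f_t$ is H\"older continuous and has finite $p$-variation for some $p<2$. The arc $K_t$ is removable for continuous $W^{1,2}$ functions on $\H$.
\end{lemma}

\begin{proof}
It suffices to treat $t=1$, because $f_1=f_{t,1}\circ f_t$. Away from the origin we write $f_1=f_{t_0,1}\circ f_{t_0}$ with $t_0$ small and apply (Z1). It remains to show that what is left near the origin shrinks to the single point $Z_1$.

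Let $D_u$ be the smallest closed half-disk centered at $0$ which contains $\H\setminus f_{t(u)}(\H)$, the point $Z_{t(u)}$, and the set $f_{t(u)}(\H\cap\{|w|\le e^u\})$. Consider the event that $f_{t(u),t(u+L)}(D_u)$ is a compact subset of $\H$ of hyperbolic diameter at most $L$.

For large $L$ this event has positive probability. Indeed, by scaling, the flow without drift zips up any given interval in a long enough time with probability close to $1$. Our flow is equivalent to it in law. Later maps do not increase hyperbolic distances.

The events for different $u$ are shifts of one another as functions of $V$. By ergodicity they occur along a sequence $u\to-\infty$. Along this sequence, Koebe's theorem bounds the diameter of $f_{t(u),1}(D_u)$ by a constant times
$$\Im Z_{t(u+L)}\,\big|f_{t(u+L),1}'(Z_{t(u+L)})\big|=\Im Z_1\,\exp\Big(-\int_{u+L}^{\log\Im Z_1}\frac{2\,dv}{1+V_v^2}\Big).$$
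This tends to $0$, and the sets $f_{t(u),1}(D_u)$ contain $Z_1$.
\end{proof}

Define
\begin{equation}\label{Mart}
M_t(w)=\frac2\gamma\log f_t(w)+Q\log f_t'(w)-\frac{\rho\log(f_t(w)-Z_t)+\bar\rho\log(f_t(w)-\overline{Z_t})}{2\gamma},
\end{equation}
with branches continuous in $t$. Since $\Re\rho=2$, we have $M_0=0$. Writing $f=f_t(w)$ and $Z=Z_t$, we compute
$$d\log f=-\frac{4+\gamma^2}{2f^2}dt-\frac{dW}{f},\qquad d\log f'=\frac{2\,dt}{f^2},\qquad d\log(f-Z)=\frac{2\,dt}{fZ},$$
and the last formula also holds with $\overline Z$ in place of $Z$. Together with (\ref{SDE}) this gives
\begin{equation}\label{dM}
dM_t(w)=-\frac{2\,dB_t}{f_t(w)} .
\end{equation}

Let $\varrho$ be a signed measure with compact support in $\H$, total mass zero and finite energy. Put
$$\cV_t(\varrho)=\iint\cG(f_t(w),f_t(w'))\,d\varrho(w)\,d\varrho(w')\ge0 .$$

\begin{lemma}\label{LemCoupling}
Let $\tilde h$ be a free field independent of the flow, and put $\mathbf h=\Re M_1+\tilde h\circ f_1$.
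\begin{itemize}
\item[(a)] The field $\mathbf h$ is a free field.
\item[(b)] For every stopping time $T\le1$ and every real $\beta$,
$$\EE\big[e^{\beta(\mathbf h,\varrho)}\mid\cF_T\big]\le\exp\big(\beta(\Re M_T,\varrho)+\tfrac12\beta^2\cV_T(\varrho)\big).$$
\item[(c)] Almost surely $\nu_{\mathbf h}[x',0]=e^\sigma\nu_{\mathbf h}[0,x]$ whenever $x'<0<x$ and $f_1(x')=f_1(x)$.
\end{itemize}
\end{lemma}

\begin{proof}
By (\ref{dM}),
$$d\langle\Re M(w),\Re M(w')\rangle=4\Re\frac1{f_t(w)}\Re\frac1{f_t(w')}\,dt=-d\cG(f_t(w),f_t(w')).$$
So $\exp(\beta(\Re M_t,\varrho)+\frac12\beta^2\cV_t(\varrho))$ is a local martingale for every complex $\beta$. At $t=1$ it equals $\EE[e^{\beta(\mathbf h,\varrho)}\mid\cF_1]$. For imaginary $\beta$ it is bounded, which gives (a). For real $\beta$ it is positive, hence a supermartingale, which gives (b).

For (c), fix $t_0>0$ and let $\mathbf k$ be the field of (Z2) built from $f_{t_0,1}$. Then
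$$\mathbf h=\mathbf k\circ f_{t_0}+Q\log|f_{t_0}'|+v\circ f_1,$$
where on $\H\setminus K_1$
$$v=-\frac1{2\gamma}\Re\big[\rho\log(\cdot-Z_1)+\bar\rho\log(\cdot-\overline{Z_1})\big].$$
Given $\cF_{t_0}$, statement (Z2) applies to $\mathbf k$ by equivalence of laws. The map $f_{t_0}$ is then deterministic, and it is analytic outside $[x_{t_0}^-,x_{t_0}^+]$. So outside this interval, arcs glued by $f_1$ have equal lengths for the field $\mathbf h-v\circ f_1$.

The function $v$ is continuous up to each side of $K_1\setminus\{Z_1\}$. The argument of $\cdot-Z_1$ is larger by $2\pi$ on the side coming from $x'<0$. So $v$ is larger there by $\pi\Im\rho/\gamma=2\sigma/\gamma$, and lengths are larger by the factor $e^\sigma$. Now let $t_0\to0$ and use that $\nu_{\mathbf h}$ has no atoms.
\end{proof}

\subsection{Coupling with the welding}\label{SecCoupling}

Fix a root $\zeta$. Adding an independent zero boundary Gaussian Free Field to the harmonic function $h\circ\tau$ gives a free field $\mathbf h_0$. The pullback of $\nu$ by $\tau$ is a constant multiple of the boundary measure of $\mathbf h_0+Q\log|\tau'|$.

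Let $v_0$ be a smooth function with compact support in $\overline\H$ which equals $Q\log|\tau'|$ on $\{|w|\le1/4\}$. By the Cameron--Martin theorem, $\mathbf h_0+v_0$ is a free field under an equivalent probability $\tilde\P$. Moreover
\begin{equation}\label{CM}
\P(A)\le C_p\,\tilde\P(A)^{1/p}\qquad\text{for all events $A$ and all }p>1,
\end{equation}
with $C_p$ independent of $\zeta$.

For each fixed real $\sigma$ we realize $\mathbf h_0+v_0$, under $\tilde\P$, as the field $\mathbf h$ of Lemma \ref{LemCoupling}. The objects $h$, $\nu$, $g$ and $g_\sigma$ are functions of this field.

Given $R$, choose $r=r(R)>0$, smaller than a suitable absolute constant, such that on $\cH_R$ we have $|s(x)|<\pi$ for $|x|\le r$. Let $T$ be the first time at which $x_t^+-x_t^-=r$. The number $(x_t^+-x_t^-)/4$ is the logarithmic capacity of the union of $K_t$ and its mirror image. Hence for $t\le T$
\begin{equation}\label{Small}
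\operatorname{diam}K_t\le r,\qquad 2t\le r^2,\qquad |f_t(w)-w|\le Cr .
\end{equation}
In particular $T<1$. By Lemma \ref{LemCoupling}(c), the map $f_T$ glues $x\in(0,x_T^+]$ to the point $x'<0$ with
\begin{equation}\label{Glue}
s(x')=-e^\sigma s(x).
\end{equation}

\section{Collapsing the flat side}\label{SecCollapse}

We first record an energy bound. Let $b$ be a function on $\R$ supported in $[-1,1]$. Suppose that $b$ is H\"older continuous with exponent $c$ and has finite $p$-variation, where $p<2$. Then its Poisson extension $Pb$ satisfies
\begin{equation}\label{Energy}
\int_\H|\nabla Pb|^2\le C\sum_{k\ge0}\min\big(\|b\|_\infty,2^{-ck}\big)^{2-p}.
\end{equation}
Here $C$ depends only on the H\"older norm and the $p$-variation of $b$, and on $c$ and $p$.

To see this, recall that the left side is a constant times $\iint|b(x)-b(y)|^2|x-y|^{-2}\,dx\,dy$. The pairs with $|x-y|\asymp2^{-k}$ contribute at most a constant times $\sum(\operatorname{osc}_Ib)^2$. This sum runs over a family of intervals of length $O(2^{-k})$ with bounded overlap, so it is at most $C\max(\operatorname{osc}_Ib)^{2-p}$. The pairs with $|x-y|\ge1$ contribute $O(\|b\|_\infty^2)$.

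\begin{lemma}\label{LemCollapse}
In the coupling of section \ref{SecCoupling}, almost surely on the event that $\cH_R$ holds and $g_\sigma$ exists, there is a univalent meromorphic function $\Phi$ on $\H$ with
$$g_\sigma\circ\tau=\Phi\circ f_T .$$
\end{lemma}

\begin{proof}
The formula defines $\Phi$ on $\H\setminus K_T$, with a pole at $f_T(i)$. Away from the pole $\Phi'$ is locally square integrable in $\H$, because $\Phi$ is injective and bounded there. The arc $K_T$ has zero area by Lemma \ref{LemArc}. Let $\psi$ be smooth with compact support in $\H\setminus\{Z_T,f_T(i)\}$. We will show that
\begin{equation}\label{Stokes}
\int_\H d(g_\sigma\circ\tau)\wedge d(\psi\circ f_T)=0 .
\end{equation}

\emph{Step 1: smoothing in the length parameter.} By (\ref{Glue}), the boundary function $b$ of $\psi\circ f_T$ has the form
$$b(x)=\eta(\log s(x))\quad(x>0),\qquad b(x)=\eta(\log|s(x)|-\sigma)\quad(x<0).$$
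The function $\eta$ has compact support in $(-\infty,\log s(x_T^+))$. By Lemma \ref{LemArc} and the definition of $\cH_R$, it is H\"older continuous and has finite $p$-variation for some $p<2$.

Let $\eta_j\to\eta$ be mollifications, and let $b_j$ be the corresponding functions of $x$. Mollification increases neither the H\"older norm nor the $p$-variation, and $b_j\to b$ uniformly. By (\ref{Energy}), the energy of $P(b_j-b)$ tends to $0$.

Multiply $P(b_j-b)$ by a fixed smooth cutoff which equals $1$ on $[-1,1]$ and has compact support in $\overline\H\setminus\{i\}$. Then add the result to $\psi\circ f_T$. We obtain continuous functions $\psi_j$ with boundary values $b_j$, such that $\nabla\psi_j\to\nabla(\psi\circ f_T)$ in $L^2$.

\emph{Step 2: extension to the flat side.} Define $\Psi_j$ on the plane as follows. Outside $\Gamma$ it equals $\psi_j\circ(g\circ\tau)^{-1}$. On $\chi(S)$ it equals $\eta_j\circ A_\sigma\circ\chi^{-1}$. On the rest of the interior of $\Gamma$ it vanishes.

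On the positive and negative boundary segments of $S$, the function $A_\sigma$ equals $\log s$ and $\log|s|-\sigma$ respectively. So the two definitions agree on $\Gamma$. For large $j$, the function $\eta_j\circ A_\sigma$ vanishes near $|s|=\pi$, since $s(x_T^+)$ and $|s(x_T^-)|$ are less than $\pi$. Thus $\Psi_j$ is continuous, has compact support, and has finite energy off $\Gamma$.

The curve $\Gamma$ bounds a H\"older domain. It therefore has zero area (\cite{JM}) and is removable for continuous $W^{1,2}$ functions (\cite{JS}). Hence $\Psi_j\in W^{1,2}(\C)$, and for $\varepsilon>0$
$$\int_\C dF_{\sigma+i\varepsilon}\wedge d\Psi_j=0 .$$

\emph{Step 3: the limit.} We compute the integral over the interior of $\Gamma$ in the coordinate $A_{\sigma+i\varepsilon}\circ\chi^{-1}$. In this coordinate $F_{\sigma+i\varepsilon}$ is conformal, and its image has area at most $4\pi$. The function $\Psi_j$ is $\eta_j$ of the real part, on a strip of width $\varepsilon$. By the Cauchy--Schwarz inequality this integral is $O(\varepsilon^{1/2}\|\eta_j'\|_2)$. Therefore
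$$\int_\H d(g_{\sigma+i\varepsilon}\circ\tau)\wedge d\psi_j\to0\qquad\text{as }\varepsilon\downarrow0 .$$
The derivatives of $g_{\sigma+i\varepsilon}\circ\tau$ are bounded in $L^2$ on the support of $\psi_j$, and they converge pointwise. So they converge weakly. Letting $\varepsilon\downarrow0$ and then $j\to\infty$ proves (\ref{Stokes}).

Identity (\ref{Stokes}) says that $\int\Phi'\,\bar\partial\psi=0$. By Weyl's lemma, $\Phi'$ extends holomorphically across $K_T\setminus\{Z_T\}$. Being square integrable, it also extends across $Z_T$. Since $\H\setminus K_T$ is connected, $\Phi$ extends as well. The extension is an open map which is injective off a set of zero area, so it is univalent.
\end{proof}

By Fubini's theorem, for almost every $\sigma$ the limit $g_\sigma$ exists almost surely. Lemma \ref{LemCollapse} and (\ref{Glue}), with $R\to\infty$, therefore complete the proof of Theorem \ref{ThAverage}.

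\section{Modulus estimate}\label{SecModulus}

To use Koebe's theorem for $\Phi$, we must keep the tip of $K_T$ away from the real line. The bound has to be deterministic on $\cH_R$.

\begin{lemma}\label{LemModulus}
Let $|\sigma|\le N$. There is $c=c(R,N)>0$ such that, almost surely on $\cH_R$, we have $\Im f_T(w)\ge c$ for all $w\in\overline\H$ with $|w|\le c$.
\end{lemma}

\begin{proof}
All constants below depend only on $R$ and $N$. Put $s^+=s(x_T^+)$. One of the numbers $|x_T^\pm|$ is at least $r/2$, so (\ref{Glue}) gives $s^+\ge c_1$.

Let $\tilde s(x)=s(x)$ for $x\ge0$, and $\tilde s(x)=-e^{-\sigma}s(x)$ for $x<0$. Define
$$b(x)=\min\{1,(2-2\tilde s(x)/s^+)_+\}.$$
This function has total variation $2$ and bounded H\"older norm. It vanishes outside $[x_T^-,x_T^+]$ and equals $1$ on an interval $[-c_2,c_2]$. By (\ref{Energy}) with $p=1$, the energy of $Pb$ is bounded. Also $Pb\ge1/2$ on a half-disk $D=\overline\H\cap\{|w|\le c_3\}$.

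By (\ref{Glue}), the function $Pb\circ f_T^{-1}$ extends continuously across $K_T$. By Lemma \ref{LemArc} it is then a Sobolev function on $\H$, with the same energy. It vanishes on $\R$ and is at least $1/2$ on the continuum $f_T(D)$.

The Loewner equation gives $|f_T'(w)|\ge\Im w/\Im f_T(w)$. So $f_T(D)$ has diameter at least $c_4$, by Koebe's theorem and (\ref{Small}). Let $y$ be the distance from $f_T(D)$ to $\R$, and let $x_0\in\R$ be a point where it is attained. Our function oscillates by at least $1/2$ on every half-circle about $x_0$ with radius between $y$ and $c_4/2$. Its energy is therefore at least a constant times $\log(c_4/2y)$. Hence $y$ is bounded below.
\end{proof}

\section{Putting it all together}\label{SecTogether}

Fix $z\in\Delta$ with $n=n(z)$ large, and a root $\zeta\in I(z)$. For $\sigma\in\overline\H$ such that $g_\sigma$ is defined, put
$$E_\sigma=1-\frac{\log g_\sigma'(z)}n\in\mathcal B,\qquad
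\Lambda^*_\sigma=\liminf_{k\to\infty}\big|\Lambda_{g_\sigma}(z,(1+1/k)\zeta)\big| .$$
The function $\sigma\mapsto E_\sigma$ is holomorphic in $\H$, and $E_{i\pi}=E(z)$.

\subsection{Large deviations for real $\sigma$}

For real $\sigma$, $\delta\in\R$ and $E\in\mathcal B$ write
$$D=1+2a-\frac{i\sigma}\pi,\qquad m=\frac2\gamma\Big(1+a-\frac{DE}2\Big),\qquad v=\frac2\gamma(1+a-\delta).$$
For $\lambda\in\C$ and $\beta\in\R$ define
\begin{equation}\label{Ell}
\ell^{\lambda,\beta}_\sigma(\delta,E)=\Re(\lambda m)-\frac{|\lambda|^2+\Re(\lambda^2(1-E))}2+\beta(v-\Re m)-\frac{\beta^2\Re E}2 .
\end{equation}
This is a real affine function of $(\delta,E)$.

\begin{lemma}\label{LemLD}
Fix $R,N,\lambda,\beta$ and numbers $0\le I<I'$. For large $n$, uniformly in $z$, $\zeta\in I(z)$ and $\sigma\in[-N,N]$,
$$\P\big(\cH_R,\ g_\sigma\text{ exists},\ \Lambda_\sigma^*\le n^{3/4},\ \ell_\sigma^{\lambda,\beta}(\delta(z),E_\sigma)\ge I'\big)\le e^{-In}.$$
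\end{lemma}

\begin{proof}
We use the coupling of section \ref{SecCoupling}. Put $w=\tau^{-1}(z)$, so that $|w|\asymp\Im w\asymp e^{-n}$. Let $\varrho$ be the uniform probability measure on $\partial B(w,\frac12\Im w)$ minus the one on $\partial B(i,\frac12)$. Under $\P$, the difference $(\mathbf h,\varrho)-h(z)$ is Gaussian with bounded mean and variance. At the cost of a probability $O(e^{-cn^{3/2}})$, we may therefore add to our event the condition
\begin{equation}\label{FieldValue}
(\mathbf h,\varrho)=nv+O(n^{3/4}).
\end{equation}
Here and below $m$ and $v$ are evaluated at $(\delta(z),E_\sigma)$.

By (\ref{dM}), the quadratic variation of $\Re(\lambda M_t(w))$ is
$$\int_0^t4\Big(\Re\frac\lambda{f_{t'}(w)}\Big)^2dt'=\Re\big(\lambda^2\log f_t'(w)\big)+|\lambda|^2\log\frac{\Im f_t(w)}{\Im w}.$$
The associated exponential is a supermartingale. Combining it with Lemma \ref{LemCoupling}(b), we get $\tilde\EE e^{X}\le1$, where
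\begin{align*}
X={}&\Re(\lambda M_T(w))-\frac12\Re\big(\lambda^2\log f_T'(w)\big)-\frac{|\lambda|^2}2\log\frac{\Im f_T(w)}{\Im w}\\
&+\beta(\mathbf h-\Re M_T,\varrho)-\frac{\beta^2}2\cV_T(\varrho).
\end{align*}

We evaluate $X$ on our event. By Lemma \ref{LemModulus} and (\ref{Small}), the points $f_T(w)$ and $Z_T$ lie in a fixed compact subset of $\H\cap\{|\cdot|<1/2\}$. The map $\Phi$ of Lemma \ref{LemCollapse} is univalent on $\H$. Its pole is close to $i$, and its residue has modulus comparable to $1$. By Koebe's theorem, $\log\Phi'$ and $\Lambda_\Phi$ are bounded on that compact set.

Now apply the chain rule to $g_\sigma\circ\tau=\Phi\circ f_T$, comparing the branches of the logarithms at $i/4$. We obtain
$$\log f_T'(w)=n(1-E_\sigma)+O(1),\qquad |\Lambda_{f_T}(w,0)|\le\Lambda_\sigma^*+O(1).$$
Consequently
$$\log(f_T(w)-Z_T)=\log w+\log f_T'(w)+\Lambda_{f_T}(w,0)=-nE_\sigma+O(n^{3/4}).$$
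The branches in the first equality agree, as one sees by letting $w\to\infty$.

The other two logarithms in (\ref{Mart}) are bounded, and so is $M_T(i)$. Hence
$$M_T(w)=n\Big(Q(1-E_\sigma)+\frac{\rho E_\sigma}{2\gamma}\Big)+O(n^{3/4})=nm+O(n^{3/4}).$$
By the mean value property, $(\Re M_T,\varrho)=\Re M_T(w)+O(1)$ and
$$\cV_T(\varrho)=-\log\big(|f_T'(w)|\Im w\big)+O(1)=n\Re E_\sigma+O(1).$$
Finally, $\log(\Im f_T(w)/\Im w)=n+O(1)$. Together with (\ref{FieldValue}), these estimates give
$$X=n\,\ell_\sigma^{\lambda,\beta}(\delta(z),E_\sigma)+O(n^{3/4}).$$
By Markov's inequality, the event has $\tilde\P$-probability at most $e^{-I'n+O(n^{3/4})}$. We conclude by (\ref{CM}) with $p$ close to $1$.
\end{proof}

The next computation is the key point. In the right variable, the rate does not depend on $\sigma$.

\begin{lemma}\label{LemRate}
For real $\sigma$, $\delta>0$ and $E\in\mathcal B$,
$$\sup_{\lambda,\beta}\ell_\sigma^{\lambda,\beta}(\delta,E)=\mathcal J\Big(\delta,\frac{2\delta}E+\frac{i\sigma}\pi\Big).$$
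\end{lemma}

\begin{proof}
First suppose that $|E-1|<1$. Write $\lambda=\lambda_1-i\lambda_2$. Then
$$|\lambda|^2+\Re(\lambda^2(1-E))=\Re E\,\Big(\lambda_2-\lambda_1\frac{\Im E}{\Re E}\Big)^2+\lambda_1^2\Big(2-\frac1{\Re(1/E)}\Big).$$
Maximizing over $\lambda_2$, $\beta$ and $\lambda_1$ shows that the supremum equals
$$\frac{|v-m|^2}{2\Re E}+\frac12\Big(\frac{\Re(m/E)}{\Re(1/E)}\Big)^2\Big(2-\frac1{\Re(1/E)}\Big)^{-1}.$$
Put $G=2\delta/E+i\sigma/\pi$ and $\xi=\Re G$. Then $\xi>\delta$, and
$$\Re\frac1E=\frac\xi{2\delta},\qquad v-m=\frac E\gamma(1+2a-G),\qquad \Re\frac mE=\frac{(1+a)\xi-(1+2a)\delta}{\gamma\delta}.$$
Since $\gamma^2=4a$, the supremum is
$$\frac1{4a}\left[\frac{\delta\,|1+2a-G|^2}\xi+\frac{\big((1+a)\xi-(1+2a)\delta\big)^2}{\xi(\xi-\delta)}\right].$$
The bracket here and the bracket in (\ref{Rate}) both expand to
$$(1+a)^2-2(1+2a)\delta+\delta\xi+\frac{a^2\delta}{\xi-\delta}+\frac{\delta(\Im G)^2}\xi .$$

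The supremum is a convex function of $E\in\mathcal B$. By this formula, it tends to infinity as $E$ approaches $\partial\mathcal B$ from inside. So it is infinite on $\partial\mathcal B$, as is the right-hand side.
\end{proof}

\subsection{Final estimates}

Enumerate the pairs $(\lambda,\beta)$ with rational coordinates, and write $\ell^1,\ell^2,\dots$ for the corresponding functions (\ref{Ell}). Let $F$ and $I$ be as in Theorem \ref{ThMain}. We may assume $I\ge0$.

Consider a number $\delta$ and a holomorphic function $\mathcal E:\H\to\mathcal B$. Call the pair $(\delta,\mathcal E)$ \emph{$N$-regular} if for each $j\le N$ the set
$$\{\sigma\in[-N,N]:\ \ell^j_\sigma(\delta,\mathcal E(\sigma))>I+1/N\}$$
has Lebesgue measure at most $1/N$.

\begin{lemma}\label{LemCompact}
There is an $N$ such that no $N$-regular pair has $(\delta,\mathcal E(i\pi))\in F$.
\end{lemma}

\begin{proof}
Otherwise, choose such a pair for every $N$ and pass to a subsequence. The numbers converge to some $\delta>0$. The functions converge locally uniformly to some $\mathcal E:\H\to\mathcal B$ with $(\delta,\mathcal E(i\pi))\in F$. Their boundary values converge weak-$*$ in $L^\infty(\R)$ to those of $\mathcal E$.

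Each $\ell^j$ is affine, with coefficients continuous in $\sigma$. So $\ell^j_\sigma(\delta,\mathcal E(\sigma))\le I$ for all $j$ and almost every real $\sigma$. By Lemma \ref{LemRate}, $\mathcal E$ is not identically zero, and hence it has no zeros. Moreover, the holomorphic function
$$G(\sigma)=\frac{2\delta}{\mathcal E(\sigma)}+\frac{i\sigma}\pi$$
has almost all its boundary values in the compact convex set $\{\mathcal J(\delta,\cdot)\le I\}$.

Both $2\delta/\mathcal E$ and $-i\sigma/\pi$ have positive real part in $\H$. So their difference $G$ belongs to the Smirnov class. A function of this class with bounded boundary values is bounded (\cite[Chapter 2]{D}). Thus $G(i\pi)$ is the Poisson average of the boundary values, and it lies in the same convex set.

But $G(i\pi)=2\delta/\mathcal E(i\pi)-1$. Hence $J(\delta,\mathcal E(i\pi))\le I$, which contradicts $I<\min_FJ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThMain}]
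We may assume that $n$ is large. By (\ref{HalfRoots}) and Fubini's theorem, it suffices to bound, uniformly in $\zeta\in I(z)$, the probability of
$$\mathcal A_\zeta=\cH_R\cap\{(\delta(z),E(z))\in F\}\cap\{|\Lambda_g(z,\zeta)|\le n^{2/3}\}.$$
Let $N$ be given by Lemma \ref{LemCompact}.

We first show that on $\mathcal A_\zeta$ the error $\Lambda_\sigma^*$ is small for most real $\sigma$. Take $z'=(1+1/k)\zeta$ with $k$ large. Then $|z-z'|\le C(|z|-1)$. By Koebe's theorem, the holomorphic function $\sigma\mapsto\Lambda_{g_\sigma}(z,z')$ has real part at least $-C$. Its value at $i\pi$ has modulus at most $2n^{2/3}$.

By Kolmogorov's weak type inequality, the set of $\sigma\in[-N,N]$ where this function exceeds $n^{3/4}$ in modulus has measure $O(n^{-1/12})$. By Fatou's lemma the same holds for $\Lambda_\sigma^*$. For large $n$ this measure is less than $1/(2N)$.

On $\mathcal A_\zeta$ the pair $(\delta(z),\sigma\mapsto E_\sigma)$ is not $N$-regular, by Lemma \ref{LemCompact}. So for some $j\le N$, the set of $\sigma\in[-N,N]$ with
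$$\Lambda_\sigma^*\le n^{3/4}\qquad\text{and}\qquad\ell_\sigma^j(\delta(z),E_\sigma)>I+1/N$$
has measure at least $1/(2N)$. By Lemma \ref{LemLD} and Fubini's theorem, the expected measure of this set on $\cH_R$ is at most $2Ne^{-In}$. Markov's inequality and a sum over $j$ give
$$\P(\mathcal A_\zeta)\le4N^3e^{-In}.\qedhere$$
\end{proof}

\end{document}
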